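\documentclass[10pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}

\DeclareMathOperator{\prob}{\mathbb{P}}
\DeclareMathOperator{\avg}{\mathbb{E}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\cost}{cost}
\DeclareMathOperator{\osc}{osc}
\newcommand{\G}{\mathcal G}
\newcommand{\cP}{\mathcal P}
\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title{The Size of Linear Programs for Community Detection}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A semidefinite relaxation of the minimum bisection problem recovers the two communities of the stochastic block model down to the information-theoretic threshold. Del Pia, Khajavirad and Kunisky showed that the metric linear programming (LP) relaxation does not, and asked what stronger LPs can do. We answer this question for all LP relaxations whose feasible region does not depend on the input graph. Fix the ratio of the two edge probabilities, and let the average degree $d$ lie above the threshold. We show that the smallest LP that recovers the planted bisection has $n^{\kappa}$ inequalities, where $\kappa=O(1)$ if $d=n^{\Omega(1)}$ and $\log\kappa=\Theta(\log n/\log d)$ if $d=n^{o(1)}$. In the logarithmic degree regime the optimal size is therefore $\exp(n^{\Theta(1/\log\log n)})$. The lower bound rests on an average-case lifting theorem from the Sherali--Adams hierarchy to arbitrary LPs. The same theorem shows that no polynomial-size LP improves on the trivial bound for the maximum cut of a sparse random graph.
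\end{abstract}

\emph{Key words:} Community detection, minimum bisection problem, linear programming, extended formulations, Sherali--Adams hierarchy

\section{Introduction}

Convex relaxation is one of the main tools for finding communities in a network. One replaces a hard partitioning problem by a convex one, and hopes that on typical inputs the optimal solution is the true partition. For semidefinite programming (SDP) this hope is supported by sharp theorems. Linear programs are cheaper to solve than semidefinite programs of the same size, so it is natural to ask whether a well-chosen linear programming (LP) relaxation can do equally well. In this paper we determine how large such an LP has to be.

\paragraph{The stochastic block model.}
In the stochastic block model (SBM) $\G_{n,p,q}$, a uniformly random \emph{planted bisection} splits $n$ nodes into two equal communities. Edges appear independently, with probability $p$ inside a community and $q$ across. We write
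\begin{equation}\label{eq:param}
d=\frac{n(p+q)}2,\qquad \eps=\frac{p-q}{p+q}
\end{equation}
for the average degree and the signal strength. A relaxation of the minimum bisection problem \emph{recovers} the planted bisection if that bisection is its unique optimal solution. In the logarithmic regime $p=\alpha\log n/n$, $q=\beta\log n/n$, no method identifies the communities with high probability when $\sqrt\alpha-\sqrt\beta<\sqrt2$~\cite{ABH}. When $\sqrt\alpha-\sqrt\beta>\sqrt2$, an SDP over $n\times n$ matrices recovers them~\cite{HWX,Ban}.

\paragraph{Linear programming relaxations.}
Del Pia, Khajavirad and Kunisky~\cite{DKK} studied the metric relaxation, which consists of the triangle inequalities and a balance constraint. They proved that it recovers the planted bisection for constant $p,q$ with $p-q>1/2$. They also proved that it fails throughout the logarithmic regime, and in part of each regime $p,q=\Theta(n^{-\omega})$. They proposed studying stronger LP relaxations.

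\paragraph{Hierarchies for graph cut problems.}
The standard way to strengthen an LP is the Sherali--Adams hierarchy, whose $k$th level has size $n^{O(k)}$. Charikar, Makarychev and Makarychev~\cite{CMM} showed that $n^{\Omega(1)}$ levels give no useful bound on the maximum cut of random graphs of constant degree. O'Donnell and Schramm~\cite{OS} showed that $n^{O(1/\log d)}$ levels do give a good bound when the degree is $d$; see also~\cite{HST,KL1}. These positive results bound the optimal value up to a constant fraction of the edges. They do not show that a relaxation is exact.

\paragraph{Lower bounds for general linear programs.}
A lower bound for one hierarchy leaves open that a different LP does better. Following Yannakakis~\cite{Yan}, one may allow any feasible region that does not depend on the input. Chan, Lee, Raghavendra and Steurer~\cite{CLRS} and Kothari, Meka and Raghavendra~\cite{KMR} lifted Sherali--Adams lower bounds to this model; a recent semidefinite analogue is~\cite{KL2}. These are worst-case results. Their hard instances hide a small instance among many unused variables, so they say nothing about a random graph on all $n$ nodes. Average-case lower bounds are known for the stable set problem~\cite{BFP}, and Brown-Cohen and Raghavendra~\cite{BCR} proved them for random constraint satisfaction problems. The latter result needs a predicate that supports a pairwise uniform distribution, which excludes cut problems. To our knowledge, no superpolynomial lower bound was known for the SBM, or for the maximum cut of a random graph.

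\paragraph{Our contribution.}
Fix $\eps\in(0,1)$ and let $d$ be above the information-theoretic threshold. Let $n^\kappa$ be the least number of inequalities in an LP relaxation that recovers the planted bisection with probability at least $1/2$. For $d=n^{o(1)}$ we prove (see Theorem~\ref{th:main})
\[
\Big(\frac1{\sin(\pi\eps/2)}\Big)^{(1-o(1))\log n/\log d}\ \le\ \kappa\ \le\ \Big(\frac1\eps\Big)^{(1+o(1))\log n/\log d}.
\]
For $d=n^{\Omega(1)}$ we prove $\kappa=O(1)$. Thus polynomial-size LPs recover the communities exactly when the degree is polynomial in $n$. In the logarithmic regime, LPs reach the threshold $\sqrt\alpha-\sqrt\beta=\sqrt2$, but the size they need is $\exp(n^{\Theta(1/\log\log n)})$, however far above the threshold $(\alpha,\beta)$ lies. For $p,q=\Theta(n^{-\omega})$ we also bound the dependence of $\kappa$ on $\eps$; for example, $\kappa=\Theta(\eps^{-2})$ when $0<\omega<1/2$. The lower bound applies to the maximum cut of Erd\H os--R\'enyi graphs as well (see Corollary~\ref{cor:maxcut}).

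The main new tool is an average-case lifting theorem (see Theorem~\ref{th:lift}). It says that a Sherali--Adams solution with correlations of bounded range, once its variables are randomly permuted and negated, is almost feasible for every small LP. No unused variables are needed. A graph has no negations, but we create them by pairing its nodes and keeping only the bisections that split every pair. We then build a Sherali--Adams solution whose correlations reach almost to distance $\log n/\log d$ (see Proposition~\ref{pr:gauss}). The upper bound comes from a deterministic condition under which a natural strengthening of the metric relaxation is exact (see Theorem~\ref{th:suff}).

\paragraph{Outline.}
Section~\ref{sec:model} defines the relaxations. Section~\ref{sec:det} gives a sufficient and a necessary condition for recovery in a given graph. Section~\ref{sec:sbm} applies them to the SBM. The lifting theorem and two facts about random graphs are proved in Section~\ref{sec:proofs}.

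\section{The minimum bisection problem and its relaxations}\label{sec:model}

Throughout, $n=2m$, $G=(V,E)$ is a graph on $V=[n]$, and logarithms are natural. A \emph{bisection} is a vector $\sigma\in\{\pm1\}^n$ with $\sum_i\sigma_i=0$, taken up to a global sign. Its cost is $\cost_G(\sigma)=\sum_{ij\in E}(1-\sigma_i\sigma_j)/2$.

We use the model of~\cite{Yan,CLRS,BCR}. An \emph{LP relaxation of size $R$} consists of
\begin{itemize}
\item a polyhedron $\cP$, of any dimension, defined by $R$ inequalities and any number of equations;
\item a point $y^\sigma\in\cP$ for each bisection $\sigma$;
\item for each graph $G$, an affine function $c_G$ with $c_G(y^\sigma)=\cost_G(\sigma)$ for all $\sigma$.
\end{itemize}
It \emph{recovers} $\sigma$ in $G$ if $y^\sigma$ is the unique minimizer of $c_G$ over $\cP$. The polyhedron may depend on $n$, $p$ and $q$, but not on $G$. It need not be symmetric or efficiently constructible. Relaxations that penalize imbalance in the objective are included, since such a penalty is constant on bisections. We need only the easy direction of Yannakakis's theorem.

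\begin{lemma}\label{lem:farkas}
For every LP relaxation of size $R$ there are nonnegative functions $f_0,\dots,f_R$ on the set of bisections with the following property. If $\theta\le\inf_\cP c_G$, then $\cost_G-\theta$ is a nonnegative combination of $f_0,\dots,f_R$. If $\theta\ge\sup_\cP c_G$, then so is $\theta-\cost_G$.
\end{lemma}

\begin{proof}
Let $f_0=1$, and let $f_i(\sigma)$ be the slack of the $i$th inequality at $y^\sigma$. By Farkas' lemma, an affine function that is nonnegative on $\cP$ agrees on $\cP$ with a nonnegative combination of the slacks and the constant $1$. Evaluate at the points $y^\sigma$.
\end{proof}

Our upper bounds use one explicit family. For $S\subseteq V$, let $\mathrm{CUT}(S)$ be the cut polytope on $S$, that is, the convex hull of the vectors $((1-\sigma_i\sigma_j)/2)_{i,j\in S}$ with $\sigma\in\{\pm1\}^S$. For $k\ge3$, with $x_{ij}=x_{ji}$ and $x_{ii}=0$, consider
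\begin{equation}\label{lpk}\tag{LP$_k$}
\begin{aligned}
\min\quad&\sum_{ij\in E}x_{ij}\\
\text{s.t.}\quad&(x_{ij})_{i,j\in S}\in\mathrm{CUT}(S)&&\forall\,S\subseteq V,\ |S|\le k,\\
&\sum_{j}x_{ij}=n/2&&\forall\,i\in V.
\end{aligned}
\end{equation}
For $k=3$ this is the metric relaxation, with balance imposed at each node. It suffices to impose the first constraint on sets of size $\min\{k,n\}$. With one nonnegative variable for each cut of each such set, \eqref{lpk} is an LP relaxation of size at most $n^k$. At a cut vector these extra variables are uniquely determined.

\section{Conditions for recovery}\label{sec:det}

\subsection{A sufficient condition for recovery}

We write $\ip{M}{W}=\sum_{i,j}M_{ij}W_{ij}$. The spectral and Frobenius norms are $\|M\|$ and $\|M\|_F$, and $|M|$ is the matrix of absolute values. Call a symmetric matrix \emph{$k$-admissible} if its principal submatrices of order at most $k-1$ are positive semidefinite.

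O'Donnell and Schramm~\cite{OS} discovered that such local conditions can certify approximate spectral bounds. For exact recovery, every error term must be proportional to the distance from the planted bisection. In the next two lemmas this distance is represented by $\tr W$. Part~(b) below is Maurey's sampling argument, which Kothari and Lin~\cite{KL1} also apply to Sherali--Adams solutions.

\begin{lemma}\label{lem:sample}
Let $k\ge3$, let $W$ be $k$-admissible, and let $M$ be symmetric.
\begin{itemize}
\item[(a)] $|\ip MW|\le\min\{\|M\|_F,\ \|\,|M|\,\|\}\cdot\tr W$.
\item[(b)] If the row sums of $|M|$ are at most $\beta$, then $\ip{M^2}W\ge-\beta^2\tr W/(k-2)$.
\end{itemize}
\end{lemma}

\begin{proof}
Part (a) follows from $|W_{ij}|\le\sqrt{W_{ii}W_{jj}}$. For (b), let $v\ne0$ be a vector. Draw $k-1$ independent indices, each equal to $i$ with probability $|v_i|/\|v\|_1$. Let $\hat v$ be the sum of the corresponding vectors $\mathrm{sign}(v_i)e_i$. Its support has size at most $k-1$, so
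\[
0\le\avg[\hat v^TW\hat v]=(k-1)(k-2)\frac{v^TWv}{\|v\|_1^2}+(k-1)\frac{\sum_i|v_i|W_{ii}}{\|v\|_1}.
\]
Hence $v^TWv\ge-\|v\|_1\sum_i|v_i|W_{ii}/(k-2)$. Summing over the rows $v$ of $M$ gives (b).
\end{proof}

\begin{lemma}\label{lem:moment}
Let $k\ge3$ and let $W$ be a $k$-admissible $n\times n$ matrix. Let $Q$ be an orthogonal projection and let $K=QKQ$ be symmetric. Let $h\ge1$ be an integer, and suppose that $Q,K,\dots,K^h$ have absolute row sums at most $2$. Then for every $\gamma\in(0,1)$,
\[
\ip KW\le\gamma\ip QW+\gamma^{1-2h}\Big(\sqrt n\,\|K\|^{2h}+\frac{16h}{k-2}\Big)\tr W.
\]
\end{lemma}

\begin{proof}
Put $K^0:=Q$, $a_j=\gamma^{-j}\ip{K^j}W$ and $\zeta=16\gamma^{-2h}\tr W/(k-2)$. Lemma~\ref{lem:sample}(b), applied to $Q$ and to $\gamma^{-i}K^i-\gamma^{-j}K^j$, gives
\begin{equation}\label{eq:convex}
a_0\ge-\zeta,\qquad a_{2i}-2a_{i+j}+a_{2j}\ge-\zeta\quad(0\le i,j\le h).
\end{equation}
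The cases $j=i+2$ imply $a_{2i+2}-a_{2i}\ge a_2-a_0-i\zeta$ for $0\le i<h$. Averaging over $i$,
\[
a_2-a_0\le\frac{a_{2h}-a_0}h+\frac{h-1}2\,\zeta\le|a_{2h}|+h\zeta.
\]
The case $(i,j)=(0,1)$ of~\eqref{eq:convex} now gives $a_1\le a_0+|a_{2h}|+h\zeta$. By Lemma~\ref{lem:sample}(a), $|a_{2h}|\le\gamma^{-2h}\sqrt n\,\|K\|^{2h}\tr W$. Multiplying by $\gamma$ completes the proof.
\end{proof}

Let $G$ have adjacency matrix $A$ and planted bisection $\sigma$, with communities $V_1,V_2$. Let $\Delta_i$ be the number of neighbors of $i$ in its own community minus the number in the other. Let $P$ be the orthogonal projection onto $\{\one,\sigma\}^\perp$.

Near the information-theoretic threshold a few nodes have unusual degrees. To allow for them, choose a set $U\subseteq V$ of typical nodes that meets both communities. Suppose that each node of $U$ has at most $b_{\rm in}$ neighbors in its own community and at most $b_{\rm out}$ in the other. Let $A'$ be the adjacency matrix of the edges with an end outside $U$. Put
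\[
b=b_{\rm in}+b_{\rm out}>0,\qquad\tau=1-|U|/n,\qquad\lambda=\|PAP\|+\|A'\|+3b\sqrt\tau.
\]

\begin{theorem}\label{th:suff}
Let $k\ge3$ and $h\ge1$ be integers and let $\gamma\in(0,1)$. Then \eqref{lpk} recovers the planted bisection if, for every node $i$,
\begin{equation}\label{eq:suff}
\Delta_i-\gamma b\,\one[i\in U]\ >\ 4\lambda+2b\gamma^{1-2h}\Big(\sqrt n\Big(\frac\lambda b\Big)^{2h}+\frac{16h}{k-2}\Big).
\end{equation}
\end{theorem}

\begin{proof}
Let $x$ be a feasible point other than the planted cut vector. Put $\delta_{ij}=x_{ij}$ if $\sigma_i=\sigma_j$, and $\delta_{ij}=1-x_{ij}$ otherwise. Then $\delta\ne0$. This map sends cut vectors to cut vectors, so $\delta$ also lies in $\mathrm{CUT}(S)$ on every set $S$ of size at most $k$. The balance constraints become $\delta\sigma=0$. With $B_{ij}=\sigma_i\sigma_jA_{ij}$, the objective value of $x$ exceeds $\cost_G(\sigma)$ by $\sum_{i<j}B_{ij}\delta_{ij}$. We must show that this quantity is positive.

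\emph{Step 1: Gram matrices.} Let $\rho=\delta\one/n$, let $\bar\rho>0$ be the average entry of $\rho$, and define
\[
W_{ij}=\frac{\rho_i+\rho_j-\delta_{ij}}2,\qquad Z=W-\frac{\bar\rho}2\,\one\one^T.
\]
The matrix $W$ is the average over $o\in V$ of the matrices with entries $(\delta_{io}+\delta_{jo}-\delta_{ij})/2$. For a cut vector this entry equals $\delta_{io}\delta_{jo}$. Hence $W$ is $k$-admissible. From $\delta\sigma=0$ we get $\rho^T\sigma=0$ and $Z\one=Z\sigma=0$, so $Z=PWP$. Averaging the triangle inequality $\delta_{jl}\le\delta_{ij}+\delta_{il}$ over $j,l$ gives $Z_{ii}=\rho_i-\bar\rho/2\ge0$. Also $\tr W=2\tr Z=n\bar\rho>0$. Since $\delta_{ij}=Z_{ii}+Z_{jj}-2Z_{ij}$,
\begin{equation}\label{eq:gap}
\sum_{i<j}B_{ij}\delta_{ij}=\sum_i\Delta_iZ_{ii}-\ip BZ.
\end{equation}

\emph{Step 2: restriction to $U$.} Let $I_U$ be the coordinate projection onto $U$ and let $N=I_UBI_U$. Then $\|N\|\le b$ and $|B-N|=A'$. By Lemma~\ref{lem:sample}(a),
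\begin{equation}\label{eq:atyp}
\ip{B-N}Z\le\|A'\|\tr W+\tfrac12\bar\rho\,n\|A'\|=\tfrac32\|A'\|\tr W.
\end{equation}
Let $U_a=U\cap V_a$. Let $Q$ be the orthogonal projection onto the vectors that are supported on $U$ and sum to zero on both $U_1$ and $U_2$. The matrix $I_UP-Q$ is block diagonal. Its block on $V_a$ is $\one_{U_a}(\one_{U_a}/|U_a|-\one_{V_a}/m)^T$, whose squared Frobenius norm is $1-|U_a|/m$. So $\|I_UP-Q\|_F=\sqrt{2\tau}$, and
\begin{equation}\label{eq:PQ}
\|PMP-QMQ\|_F\le3\sqrt\tau\,\|M\|\qquad\text{whenever }M=I_UMI_U.
\end{equation}
Put $K=QNQ/b$. The matrix $\mathrm{Diag}(\sigma)$ commutes with $P$, so $\|PBP\|=\|PAP\|$. Together with~\eqref{eq:PQ} this gives $\|K\|\le\lambda/b$. Applying~\eqref{eq:PQ} to $N$ and to $I_U$, and using Lemma~\ref{lem:sample}(a) and $Z=PWP$, we get
\begin{equation}\label{eq:compare}
\ip NZ\le b\ip KW+3b\sqrt\tau\tr W,\qquad\ip QW\le\sum_{i\in U}Z_{ii}+3\sqrt\tau\tr W.
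\end{equation}

\emph{Step 3: row sums.} Let $\osc(v)=\max_{a\in\{1,2\}}(\max_{U_a}v-\min_{U_a}v)$, and note that $\osc(Qv)=\osc(v)$. Suppose that $v=Qv$. Then the intervals $J_a=[\min_{U_a}v,\max_{U_a}v]$ contain $0$. Hence $\|v\|_\infty\le\osc(v)$, and $(Nv)_i\in b_{\rm in}J_a-b_{\rm out}J_{3-a}$ for all $i\in U_a$. It follows that $\osc(Kv)\le\osc(v)$. For an arbitrary vector $v$ and $j\ge0$ we conclude that $\|K^jQv\|_\infty\le\osc(v)\le2\|v\|_\infty$. Thus $Q$ and all powers of $K$ have absolute row sums at most $2$.

We may therefore apply Lemma~\ref{lem:moment}. Combined with~\eqref{eq:atyp} and~\eqref{eq:compare}, it yields
\[
\ip BZ\le\gamma b\sum_{i\in U}Z_{ii}+\Big[2\lambda+b\gamma^{1-2h}\Big(\sqrt n\Big(\frac\lambda b\Big)^{2h}+\frac{16h}{k-2}\Big)\Big]\tr W.
\]
Since $Z_{ii}\ge0$ and $\tr W=2\sum_iZ_{ii}>0$, condition~\eqref{eq:suff} makes~\eqref{eq:gap} positive.
\end{proof}

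\subsection{A necessary condition for recovery}

Any single graph is solved by a small LP tailored to it. A condition that applies to all LPs must therefore concern many graphs at once, and we use the relabelings of one graph.

We begin on the cube $\{\pm1\}^m$. Write $\avg_x$ for the uniform average and $\chi_T(x)=\prod_{i\in T}x_i$. A \emph{$k$-local pseudo-density} is a polynomial $\phi=\sum_{|T|\le k}\hat\phi(T)\chi_T$ with $\hat\phi(\emptyset)=1$ such that
\[
\sum_{T\subseteq S}\hat\phi(T)\chi_T(x)\ge0\qquad\text{for all $x$ and all $|S|\le k$}.
\]
In other words, $\phi$ induces a probability distribution on any $k$ coordinates, so it is a Sherali--Adams solution. In particular $|\hat\phi(T)|\le1$. We set $\hat\phi(T)=0$ for $|T|>k$. We say that $\phi$ has \emph{range $D$} if there is a graph $\Gamma$ on $[m]$, of maximum degree at most $D$, such that $\hat\phi(T)=0$ whenever the induced subgraph $\Gamma[T]$ has an isolated node.

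A \emph{signed permutation} $g=(\pi,z)$ consists of a permutation $\pi$ of $[m]$ and a vector $z\in\{\pm1\}^m$. It acts on functions by $f^g(x)=f(x')$, where $x'_{\pi(i)}=z_ix_i$. The following lifting theorem is proved in Section~\ref{sec:liftproof}.

\begin{theorem}\label{th:lift}
Let $\eta\in(0,1)$, let $m$ be sufficiently large in terms of $\eta$, and let $k$ be an integer with $80/\eta\le k\le m^{\eta/20}$. Let $\phi$ be a $k$-local pseudo-density of range $m^{1-\eta}$. Let $\mathcal F$ be a family of at most $m^{\eta k/16}$ nonnegative functions on $\{\pm1\}^m$. If $g$ is a uniformly random signed permutation, then with probability at least $1-m^{-\eta k/16}$, every nonnegative combination $f$ of members of $\mathcal F$ satisfies
\[
\avg_x[\phi^gf]\ge-\frac2m\max_xf(x).
\]
\end{theorem}

Next we construct pseudo-densities of bounded range. Call a simple graph \emph{$(\ell,k,\mu)$-sparse} if
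\begin{itemize}
\item[(i)] it has no cycle of length at most $\ell+1$;
\item[(ii)] any two nodes are joined by at most $\mu$ paths of length at most $\ell$;
\item[(iii)] for any set $S$ of at most $k$ nodes, the paths of length at most $\ell$ with both ends in $S$ together use at most $\mu\ell k$ edges.
\end{itemize}
As in~\cite{CMM}, we take signs of Gaussian variables whose correlations decay with distance. We prove positive definiteness by a different argument, which does not need short paths to be unique. This is what will let $\ell$ approach $\log n/\log d$.

\begin{proposition}\label{pr:gauss}
Let $\ell\ge1$ and $k\ge2$. Let $F$ be an $(\ell,k,\mu)$-sparse graph on $[m]$, with edge signs $s_{ij}\in\{\pm1\}$, in which every ball of radius $\ell$ has at most $D$ nodes. Let $\gamma\in(0,1)$ and $t=\sin(\pi\gamma/2)$, and suppose that
\begin{equation}\label{eq:kcond}
4\mu^2\ell k\,t^{\ell+1}<1-t^2.
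\end{equation}
Then there is a $k$-local pseudo-density $\phi$ of range $D$ with $\hat\phi(\{i,j\})=\gamma s_{ij}$ for every edge $ij$ of $F$.
\end{proposition}

\begin{proof}
Give a path of length $r$ the weight $t^r$ times the product of its signs. Let $X_{ij}$ be the total weight of the paths from $i$ to $j$ of length at most $\ell$. Then $X_{ii}=1$, and $X_{ij}=ts_{ij}$ on edges by (i). We claim that the principal submatrix $X_S$ is positive definite whenever $|S|\le k$.

Let $H$ be the subgraph formed by $S$ and the paths in (iii), and let $\Lambda$ be its diagonal degree matrix. Let $A_r$ be the symmetric matrix that counts, with signs, the non-backtracking walks of length $r$ in $H$. These matrices satisfy the classical recursion
\[
A_0=I,\qquad A_1^2=A_2+\Lambda,\qquad A_1A_r=A_{r+1}+(\Lambda-I)A_{r-1}\quad(r\ge2).
\]
Put $Y(u)=\sum_{r=0}^\ell u^rA_r$. By (i), non-backtracking walks of length at most $\ell$ are paths, so $X_S$ is a principal submatrix of $Y(t)$. The recursion gives
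\begin{equation}\label{eq:ihara}
\big(I-uA_1+u^2(\Lambda-I)\big)Y(u)=(1-u^2)I-u^{\ell+1}A_{\ell+1}+u^{\ell+2}(\Lambda-I)A_\ell.
\end{equation}
A non-backtracking walk of length $\ell+1$ from a node $v$ consists of a path of length $\ell$ to some node $w$, followed by an edge at $w$. By (ii) and (iii), the absolute column sums of $A_{\ell+1}$ are therefore at most $\sum_w\mu\deg_H(w)\le2\mu^2\ell k$. The same bound holds for $(\Lambda-I)A_\ell$. By~\eqref{eq:kcond}, the right-hand side of~\eqref{eq:ihara} is invertible for all $u\in[0,t]$, and hence so is $Y(u)$. The matrix $Y(u)$ is symmetric and continuous in $u$, and $Y(0)=I$. So $Y(t)$ is positive definite, which proves the claim.

For $|S|\le k$, consider the law of the signs of a centered Gaussian vector with covariance $X_S$. These laws are consistent under taking marginals, so their moments define a $k$-local pseudo-density $\phi$. On an edge, $\hat\phi(\{i,j\})=\frac2\pi\arcsin(ts_{ij})=\gamma s_{ij}$. Let $\Gamma$ join distinct nodes at distance at most $\ell$ in $F$. If $i$ is isolated in $\Gamma[T]$, then the $i$th Gaussian variable is independent of the others in $T$, and so $\hat\phi(T)=0$.
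\end{proof}

We now return to bisections. Group the nodes into the pairs $\{i,i+m\}$, $i\in[m]$. The \emph{fold} of $G$ is the multigraph on $[m]$ obtained by merging each pair into one node. An edge gets the sign $+1$ if its ends in $G$ are both at most $m$ or both larger than $m$, and the sign $-1$ otherwise. Every $x\in\{\pm1\}^m$ gives a bisection $(x,-x)$, and we write $\tilde c_G(x)=\cost_G(x,-x)$. An edge of the fold with ends $i,j$ and sign $s$ contributes $(1-sx_ix_j)/2$ to $\tilde c_G(x)$.

For a signed permutation $g=(\pi,z)$, let $G^g$ be the relabeling of $G$ that moves pair $\pi(i)$ to pair $i$, exchanging its two nodes if $z_i=-1$. Then $\tilde c_{G^g}=(\tilde c_G)^g$.

\begin{theorem}\label{th:nec}
Let $\eta,m,k$ be as in Theorem~\ref{th:lift}, and let $\ell,\mu,\gamma,t$ be as in Proposition~\ref{pr:gauss}, so that \eqref{eq:kcond} holds. Suppose that deleting $e_0$ edges from the fold of $G$ leaves an $(\ell,k,\mu)$-sparse graph whose balls of radius $\ell$ have at most $m^{1-\eta}$ nodes. Then for every LP relaxation of size at most $m^{\eta k/16}-1$, each of the inequalities
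\[
\inf_\cP c_{G^g}\le\frac{1-\gamma}2|E|+e_0+\frac{2|E|}m,\qquad\sup_\cP c_{G^g}\ge\frac{1+\gamma}2|E|-e_0-\frac{2|E|}m
\]
holds with probability at least $1-m^{-\eta k/16}$ over $g$. When the first one holds, the relaxation recovers no bisection of $G^g$ whose cost exceeds its right-hand side.
\end{theorem}

\begin{proof}
Let $\phi$ be given by Proposition~\ref{pr:gauss}. A retained edge contributes $(1-\gamma)/2$ to $\avg_x[\phi\,\tilde c_G]$, and a deleted edge contributes between $0$ and $1$. Apply Theorem~\ref{th:lift} to the functions $x\mapsto f_i(x,-x)$ from Lemma~\ref{lem:farkas}, and take $g$ for which its conclusion holds. Let $\theta=\inf_\cP c_{G^g}$; we may assume $\theta\ge0$. Then $\tilde c_{G^g}-\theta$ is a nonnegative combination of these functions, and is at most $|E|$. Hence
\[
-\frac{2|E|}m\le\avg_x[\phi^g(\tilde c_{G^g}-\theta)]=\avg_x[\phi\,\tilde c_G]-\theta\le\frac{1-\gamma}2|E|+e_0-\theta.
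\]
For the second inequality, reverse all signs before applying Proposition~\ref{pr:gauss}. Then argue in the same way with the function $\theta-\tilde c_{G^g}$, where now $\theta=\sup_\cP c_{G^g}$ and we may assume $\theta\le|E|$.
\end{proof}

\section{The stochastic block model}\label{sec:sbm}

Let $G\sim\G_{n,p,q}$, with $d$ and $\eps$ as in~\eqref{eq:param}. Thus $p=(1+\eps)d/n$ and $q=(1-\eps)d/n$. An event holds \emph{with high probability} if its probability tends to $1$ as $n\to\infty$. We say that the model is \emph{above the threshold} if
\begin{equation}\label{eq:IT}
\liminf_{n\to\infty}\frac{n(\sqrt p-\sqrt q)^2}{\log n}>2.
\end{equation}
In the logarithmic regime this is the condition $\sqrt\alpha-\sqrt\beta>\sqrt2$. It implies $d\ge\log n$ for large $n$. For fixed $\eps>0$ it holds automatically when $d/\log n\to\infty$.

\subsection{Recovery in SBM}

To apply Theorem~\ref{th:suff} we need two facts. The first is a standard spectral estimate. The second is proved in Section~\ref{sec:degproof}.

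\begin{proposition}[Theorem 5.2 of~\cite{LR}]\label{pr:spec}
Let $A$ be the adjacency matrix of a random graph on $n$ nodes with independent edges, each of probability at most $d'/n$, where $d'\ge\log n$. Then $\|A-\avg A\|\le C\sqrt{d'}$ with high probability, for an absolute constant $C$.
\end{proposition}

\begin{proposition}\label{pr:deg}
Fix $\eps,\xi\in(0,1)$ and assume~\eqref{eq:IT}. Let $U$ be the set of nodes whose numbers of neighbors in their own and in the other community are within a factor $1\pm\xi$ of $np/2$ and $nq/2$, respectively. There is a constant $c_0>0$ such that, with high probability,
\[
\tau\le1/d,\qquad\|A'\|=O(\sqrt d),\qquad\min_i\Delta_i\ge c_0d.
\]
If $d/\log n\to\infty$, then $U=V$ with high probability.
\end{proposition}

\begin{theorem}\label{th:rec}
Fix $0<\gamma<\eps<1$ and $\eta>0$, and assume~\eqref{eq:IT}. There is a constant $C$ such that \eqref{lpk} recovers the planted bisection with high probability whenever the integers $h=h(n)$ and $k=k(n)$ satisfy
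\[
d^{2h}\ge n^{1+\eta},\qquad k\ge Ch\gamma^{-2h}.
\]
If $d/\log n\to\infty$ and $\gamma=\eps/2$, one may take $C=256$.
\end{theorem}

\begin{proof}
Condition on the planted bisection. Choose $\xi\in(0,1)$ with $c_1:=\eps-\xi-\gamma(1+\xi)>0$, and let $U$ be as in Proposition~\ref{pr:deg}. We may take $b=(1+\xi)d$, and $\Delta_i\ge(\eps-\xi)d$ for $i\in U$. So the left-hand side of~\eqref{eq:suff} is at least $c_1d$ on $U$, and with high probability at least $c_0d$ outside $U$.

Since $P(\avg A)P=-pP$, Propositions~\ref{pr:spec} and~\ref{pr:deg} give $\lambda=O(\sqrt d)$ with high probability. As $d\to\infty$, it follows that
\[
\sqrt n\Big(\frac\lambda{\gamma b}\Big)^{2h}\le\sqrt n\,d^{-(1-o(1))h}\le n^{-\eta/2+o(1)}.
\]
For $C\ge4$ we have $k-2\ge k/2$, so the right-hand side of~\eqref{eq:suff} is at most $(128\gamma/C+o(1))d$. Theorem~\ref{th:suff} applies once $C$ is large. For the last statement, take $\xi=\eps/8$. Then $c_1>\eps/4=128\gamma/256$, and $c_0$ plays no role because $U=V$.
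\end{proof}

\subsection{Non-recovery in SBM}

The next proposition, proved in Section~\ref{sec:pathproof}, verifies the hypothesis of Theorem~\ref{th:nec}. In this subsection $p$ and $q$ are arbitrary subject to $d\ge1$. In particular $p=q$ is allowed.

\begin{proposition}\label{pr:sparse}
Fix $\eta\in(0,1/2)$ and put $\mu=4^{\lceil2/\eta\rceil}$. Suppose that $d\ge1$, $\ell\ge1$, $(4d)^\ell\le n^{1-2\eta}$ and $2\le k\le m^{\eta/20}$. Then with high probability one can delete $o(dn)$ edges from the fold of $G$ to obtain an $(\ell,k,\mu)$-sparse graph whose balls of radius $\ell$ have at most $m^{1-\eta}$ nodes.
\end{proposition}

\begin{theorem}\label{th:nonrec}
For every $\eta\in(0,1/2)$ there is $c>0$ with the following property. Fix $\gamma\in(0,1)$ and let $t=\sin(\pi\gamma/2)$. Suppose that $d\ge1$ and that the positive integers $\ell=\ell(n)$ and $k=k(n)$ satisfy
\[
(4d)^\ell\le n^{1-2\eta},\qquad\frac1c\le k\le\min\Big\{n^c,\ \frac{c(1-t^2)}{\ell\,t^{\ell+1}}\Big\}.
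\]
Then every LP relaxation of size at most $n^{ck}$ satisfies, with high probability,
\[
\inf_\cP c_G\le\Big(\frac{1-\gamma}2+o(1)\Big)|E|,\qquad\sup_\cP c_G\ge\Big(\frac{1+\gamma}2-o(1)\Big)|E|.
\]
If $\limsup\eps<\gamma$, then with high probability the relaxation does not recover the planted bisection.
\end{theorem}

\begin{proof}
Take $\mu$ from Proposition~\ref{pr:sparse} and $c=\min\{\eta/80,\,1/(8\mu^2)\}$. For large $n$, all numerical hypotheses of Theorem~\ref{th:nec} hold. By Chebyshev's inequality, with high probability $|E|=(1+o(1))dn/2$ and the planted bisection has cost $((1-\eps)/2+o(1))|E|$. By Proposition~\ref{pr:sparse}, with high probability Theorem~\ref{th:nec} applies to $G$ with $e_0=o(|E|)$. Hence the two bounds hold with high probability for $G^g$, where $g$ is uniform and independent of $G$. The SBM is invariant under relabeling, so $G^g$ has the same law as $G$. If $\limsup\eps<\gamma$, the first bound is below the cost of the planted bisection.
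\end{proof}

The proof shows more than non-recovery: the optimal value of the LP misses the planted cost by a constant fraction of the edges.

An LP relaxation of the maximum cut problem is defined as in Section~\ref{sec:model}, with a point $y^\sigma$ for every $\sigma\in\{\pm1\}^n$, and its value is $\sup_\cP c_G$. It is in particular an LP relaxation in our sense. An Erd\H os--R\'enyi graph of average degree $d$ has maximum cut $(1/2+O(d^{-1/2}))|E|$ with high probability, so the next result gives integrality gaps close to $2$ when $d$ is large.

\begin{corollary}\label{cor:maxcut}
For every $\delta\in(0,1)$ there is $c'>0$ with the following property. Let $G$ be an Erd\H os--R\'enyi graph with edge probability $d/n$, where $2\le d\le n^{o(1)}$. Then every LP relaxation of the maximum cut problem of size at most $n^{n^{c'/\log d}}$ has value at least $(1-\delta)|E|$ with high probability.
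\end{corollary}

\begin{proof}
Apply Theorem~\ref{th:nonrec} with $p=q$, $\eta=1/4$, $\gamma=1-\delta$ and $\ell=\lfloor\log n/(2\log4d)\rfloor$. Then $\ell\to\infty$, and the largest admissible $k$ satisfies $\log(ck)=\Omega(\log n/\log d)$.
\end{proof}

\subsection{The optimal size}

We can now prove the main result. Define $\kappa=\kappa(n,p,q)$ so that $n^\kappa$ is the least size of an LP relaxation that recovers the planted bisection in $\G_{n,p,q}$ with probability at least $1/2$.

\begin{theorem}\label{th:main}
Fix $\eps\in(0,1)$, assume~\eqref{eq:IT}, and let $L=\log n/\log d$.
\begin{enumerate}
\item If $L\to\infty$, then
\[
\log\frac1{\sin(\pi\eps/2)}-o(1)\ \le\ \frac{\log\kappa}L\ \le\ \log\frac1\eps+o(1).
\]
\item If $L=O(1)$, then $\kappa=O(1)$.
\item If $d=\Theta(n^{1-\omega})$ with $\omega\in(0,1)$, and $L_0=1/(1-\omega)$, then for all large $n$
\[
c_\omega\,\eps^{-\lceil L_0\rceil}\ \le\ \kappa\ \le\ C_\omega\,\eps^{-2\lfloor L_0/2\rfloor-2},
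\]
where $c_\omega,C_\omega>0$ depend only on $\omega$.
\end{enumerate}
All upper bounds are attained by \eqref{lpk}, which succeeds with high probability.
\end{theorem}

\begin{proof}
Fix $\gamma<\eps$ and $\eta>0$. Theorem~\ref{th:rec} with $h=\lceil(1+\eta)L/2\rceil$ gives $\kappa\le\lceil Ch\gamma^{-2h}\rceil$. This proves Part~2. Letting $\gamma\to\eps$ and $\eta\to0$ proves the upper bound in Part~1.

For the lower bound in Part~1, fix $\gamma\in(\eps,1)$ and $\eta\in(0,1/2)$. In Theorem~\ref{th:nonrec} take
\[
\ell=\Big\lfloor\frac{(1-2\eta)\log n}{\log4d}\Big\rfloor=(1-2\eta-o(1))L,\qquad k=\Big\lfloor\frac{c(1-t^2)}{\ell\,t^{\ell+1}}\Big\rfloor.
\]
Here $k\to\infty$ because $L\to\infty$, and $k=n^{o(1)}$ because $d\to\infty$. So the theorem applies, and $\log\kappa\ge\log(ck)=(1-2\eta-o(1))L\log(1/t)$. Let $\gamma\to\eps$ and $\eta\to0$.

For the upper bound in Part~3, use the last statement of Theorem~\ref{th:rec} with $h=\lfloor L_0/2\rfloor+1$, noting that $2h>L_0$. For the lower bound, let $\ell=\lceil L_0\rceil-1$. Since $1\le\ell<L_0$, we have $(4d)^\ell\le n^{1-2\eta}$ for some $\eta=\eta(\omega)>0$ and all large $n$. If $\eps$ is below a suitable constant $\eps_0(\omega)$, apply Theorem~\ref{th:nonrec} with $\gamma=2\eps$, so that $t\le\pi\eps$, and with $k=\lfloor c(\pi\eps)^{-\ell-1}/(2\ell)\rfloor$. For $\eps\ge\eps_0(\omega)$ it suffices to show $\kappa\ge1/2$. A unique minimizer is a vertex, so at least half of the points $y^\sigma$ are vertices of $\cP$. These points are distinct, because their costs differ on some one-edge graph. A polyhedron with $R$ inequalities has at most $2^R$ vertices, so $R\ge n/2$ for large $n$.
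\end{proof}

In the logarithmic regime, with $\alpha>\beta>0$ and $\sqrt\alpha-\sqrt\beta>\sqrt2$, Part~1 places the optimal size between
\[
\exp\big(n^{(a-o(1))/\log\log n}\big)\quad\text{and}\quad\exp\big(n^{(a'+o(1))/\log\log n}\big),
\]
where $a=-\log\sin\big(\frac\pi2\cdot\frac{\alpha-\beta}{\alpha+\beta}\big)>0$ and $a'=\log\frac{\alpha+\beta}{\alpha-\beta}$. We have $a'-a\le\log(\pi/2)$, so $a/a'\to1$ as $\alpha/\beta\to1$. The two exponents in Part~3 agree when $L_0$ is not an integer and $\lceil L_0\rceil$ is even.

We do not determine the exact constant between $a$ and $a'$. The gap arises from taking signs of Gaussian variables in Proposition~\ref{pr:gauss}, and any better pseudo-density of bounded range could be used in Theorem~\ref{th:lift} without change. Our lower bounds concern recovery in the sense of~\cite{DKK}. They do not rule out algorithms that round a fractional solution, or that choose their constraints after seeing the graph.

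\section{Technical proofs}\label{sec:proofs}

\subsection{Proof of Theorem~\ref{th:lift}}\label{sec:liftproof}

We use the hypercontractive inequality~\cite[Theorem 9.21]{OD}: if $Y$ is a polynomial of degree at most $s$ in independent uniform signs and $r\ge2$, then
\begin{equation}\label{eq:hyper}
(\avg|Y|^r)^{1/r}\le r^{s/2}(\avg Y^2)^{1/2}.
\end{equation}
We also use a simple change of measure. If a probability measure $\nu$ has density at most $e^r$ with respect to the underlying one, then any random variable $Y$ satisfies
\begin{equation}\label{eq:change}
(\avg_\nu Y^2)^{1/2}\le(\avg_\nu|Y|^r)^{1/r}\le e\,(\avg|Y|^r)^{1/r}.
\end{equation}

The main step concerns a single function. We suppose that the set of bad signed permutations is not very small, pass to a well-spread subset of it, and show that the average of $\avg_x[\phi^gf]$ over this subset is positive. Fixing a maximal set of coordinates to obtain a spread distribution is an idea from~\cite{GLMWZ,KMR}. Hypercontractivity was used for LP lower bounds in~\cite{Faw}.

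\begin{lemma}\label{lem:one}
Let $\eta,m,k,\phi$ be as in Theorem~\ref{th:lift}. If $1/m\le f\le m^{3k-1}$ and $\avg_xf\le2$, then
\[
\prob_g\big[\avg_x[\phi^gf]<0\big]\le m^{-\eta k/8}.
\]
\end{lemma}

\begin{proof}
Let $\cB$ be the event in question, and suppose that $\prob[\cB]>m^{-\eta k/8}$. Put $r=3k\log m$, so that $e^r=m^{3k}$.

\emph{Step 1: a spread part of $\cB$.} For $J\subseteq[m]$ write $g_J=(\pi(i),z_i)_{i\in J}$. Among all sets $J$ and possible values $a$ of $g_J$ with
\[
\prob[\cB\mid g_J=a]\ge m^{\eta|J|/4}\prob[\cB],
\]
choose a pair with $|J|$ largest. The empty set qualifies, so such a pair exists. The left-hand side is at most $1$, so $|J|<k/2$. Let $\prob_a$ be the law of $g$ given $g_J=a$, and let $\prob_*$ be the law of $g$ given both $g_J=a$ and $\cB$. Write $\avg_*$ for expectation under $\prob_*$. Since $\prob_a[\cB]\ge\prob[\cB]$, the density of $\prob_*$ with respect to $\prob_a$ is at most $e^r$. By Bayes' rule and the maximality of $J$, for every $I$ disjoint from $J$ and every $a'$,
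\begin{equation}\label{eq:spread}
\prob_*[g_I=a']\le m^{\eta|I|/4}\prob_a[g_I=a'].
\end{equation}

\emph{Step 2: most sets contain an isolated node.} Let $\Gamma$ be the graph that witnesses the range of $\phi$. Let $I$ be disjoint from $J$, with $1\le s=|I|\le k$. Let $\cE_I$ be the event that every node of $\pi(I)$ has a $\Gamma$-neighbor in $\pi(I\cup J)$.

On $\cE_I$ there is a set $I'\subseteq I$, with $|I'|\ge s/2$, such that every node of $\pi(I')$ has a neighbor in $\pi((I\cup J)\setminus I')$. To see this, take the isolated nodes of $\Gamma[\pi(I)]$, together with the larger color class of a spanning tree of each other component.

Fix $I'$. Under $\prob_a$, reveal $\pi$ on $I\setminus I'$ first, and then on $I'$ one element at a time. Each of the latter images is uniform over at least $m/2$ values, and has to fall in a set of size at most $2km^{1-\eta}$. A union bound over $I'$ gives $\prob_a[\cE_I]\le2^s(4km^{-\eta})^{s/2}$. Given $g_J=a$, the event $\cE_I$ is determined by $g_I$. So by~\eqref{eq:spread},
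\begin{equation}\label{eq:rare}
\prob_*[\cE_I]\le\big(4\sqrt k\,m^{-\eta/4}\big)^s.
\end{equation}

\emph{Step 3: expansion outside $J$.} Fix the coordinates of $x$ in $J$ to $u\in\{\pm1\}^J$. For $I\subseteq[m]\setminus J$, let $f_I(u)$ and $\phi^g_I(u)$ be the coefficients of $\chi_I$ in the restrictions of $f$ and $\phi^g$. Explicitly,
\begin{equation}\label{eq:coef}
\phi^g_I(u)=\chi_I(z)\sum_{T\subseteq J}\hat\phi(\pi(T\cup I))\chi_T(z)\chi_T(u).
\end{equation}
Given $g_J=a$, the function $\psi:=\phi^g_\emptyset$ does not depend on the rest of $g$. It is nonnegative and has mean $1$. By Parseval's identity,
\begin{equation}\label{eq:expand}
\avg_x[\phi^gf]=\avg_u\Big[\psi(u)f_\emptyset(u)+\sum_{s=1}^kY_s(u)\Big],\qquad Y_s(u)=\sum_{|I|=s}f_I(u)\phi^g_I(u).
\end{equation}
By the definition of range, $\phi^g_I(u)=0$ unless $\cE_I$ holds. Moreover, for $|I|=s$,
\[
|\phi^g_I(u)|\le w_s(u):=\begin{cases}\psi(u)&\text{if }s\le k/2,\\2^s&\text{if }s>k/2.\end{cases}
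\]
In the first case $|I\cup J|\le k$, so the marginal of $\phi^g$ on $I\cup J$ is nonnegative. Its restriction to $u$ has mean $\psi(u)$, and this mean bounds each of its coefficients. In the second case, \eqref{eq:coef} has $2^{|J|}\le2^s$ terms, each of absolute value at most $1$.

\emph{Step 4: bounding $Y_s$.} Fix $u$ and $s$, and drop $u$ from the notation. The restriction of $f$, divided by its mean $f_\emptyset\ge1/m$, is a probability density $\nu$ bounded by $e^r$. The polynomial $Y=\sum_{|I|=s}f_I\chi_I$ satisfies $\avg Y^2=f_\emptyset\avg_\nu Y$. By~\eqref{eq:hyper} and~\eqref{eq:change} we get the level-$s$ inequality
\[
\sum_{|I|=s}f_I^2\le e^2r^sf_\emptyset^2.
\]
Let $\Sigma_s=\sum_{|I|=s}f_I^2\,\one[\cE_I]$, which depends on $g$ only through $\pi$. By~\eqref{eq:rare},
\begin{equation}\label{eq:var}
\avg_*\Sigma_s\le e^2f_\emptyset^2\big(4r\sqrt k\,m^{-\eta/4}\big)^s.
\end{equation}

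Under $\prob_a$ and given $\pi$, the signs $z_i$ with $i\notin J$ are independent and uniform. By~\eqref{eq:coef}, $Y_s$ is a polynomial of degree at most $s$ in these signs, with second moment at most $w_s^2\Sigma_s$. By~\eqref{eq:hyper}, the variable $Y_s/\sqrt{\Sigma_s}$, with $0/0:=0$, has $L^r$ norm at most $w_sr^{s/2}$ given $\pi$, and hence also under $\prob_a$. By~\eqref{eq:change}, its $L^2$ norm under $\prob_*$ is at most $ew_sr^{s/2}$. The Cauchy--Schwarz inequality and~\eqref{eq:var} now give
\[
\avg_*|Y_s|\le e^2w_sf_\emptyset\big(2rk^{1/4}m^{-\eta/8}\big)^s\le2^{-s}w_sf_\emptyset\,m^{-\eta s/20}.
\]
The last step holds for large $m$, because $k\le m^{\eta/20}$ implies $2rk^{1/4}m^{-\eta/8}\le6m^{-\eta/16}\log m$.

\emph{Step 5: conclusion.} For large $m$, the terms with $s\le k/2$ sum to at most $\psi f_\emptyset/2$. The terms with $s>k/2$ sum to at most $2m^{-\eta k/40}f_\emptyset\le2m^{-2}f_\emptyset$. Since $f_\emptyset\ge1/m$ and $\avg_uf_\emptyset\le2$, identity~\eqref{eq:expand} gives
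\[
\avg_*\avg_x[\phi^gf]\ge\frac12\avg_u[\psi f_\emptyset]-\frac4{m^2}\ge\frac1{2m}-\frac4{m^2}>0.
\]
This is a contradiction, because $\prob_*$ is supported on $\cB$.
\end{proof}

We deduce Theorem~\ref{th:lift} by discarding the points where some function is very large, as in~\cite{CLRS}. Write $\mathcal F=\{f_1,\dots,f_R\}$. After removing zero functions and rescaling, we may assume $\avg_xf_i=1$ for all $i$. Let $\Omega$ be the set of $x$ such that $f_i(x)\le m^{2k}$ for all $i$. By Markov's inequality, its complement has measure at most $Rm^{-2k}$.

Apply Lemma~\ref{lem:one} to each function $f_i\one_\Omega+1/m$, and recall that $\avg_x\phi^g=1$. With probability at least $1-Rm^{-\eta k/8}\ge1-m^{-\eta k/16}$,
\[
\avg_x[\phi^gf_i\one_\Omega]\ge-1/m\qquad\text{for all }i.
\]
Suppose that this holds, and let $f=\sum_i\lambda_if_i$ with $\lambda_i\ge0$. Then $\sum_i\lambda_i=\avg_xf\le\max f$. Also $|\phi^g|\le\sum_{j\le k}\binom mj\le m^k$. Splitting the average over $\Omega$ and its complement, we get
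\[
\avg_x[\phi^gf]\ge-\Big(\frac1m+m^k\cdot Rm^{-2k}\Big)\max f\ge-\frac2m\max f.
\]
This proves the theorem.\qed

\subsection{Proof of Proposition~\ref{pr:deg}}\label{sec:degproof}

Condition on the planted bisection, and recall that $d\ge\log n$. By the Chernoff bound, there is $c=c(\eps,\xi)>0$ such that the following holds for any fixed $j$ and all large $n$. Take a node $u$, and ignore its edges to $j$ prescribed nodes. With probability at least $1-e^{-cd}$, its two remaining neighbor counts are within a factor $1\pm\xi/2$ of $np/2$ and $nq/2$. In that case $u\in U$, whatever the ignored edges are.

In particular $\avg\tau\le e^{-cd}$. Markov's inequality gives $\tau\le1/d$ with high probability, and gives $U=V$ with high probability if $d/\log n\to\infty$.

Next, consider a node $v$ and $j$ other nodes $u_1,\dots,u_j$. The edges $vu_i$, and the sets of edges from each $u_i$ to the remaining $n-j-1$ nodes, are independent. So the probability that some node has $j$ neighbors outside $U$ is at most $n(2de^{-cd})^j\le n^{1-cj/2}$. This is $o(1)$ for a large constant $j$. By the Chernoff bound, all degrees are at most $6d$ with high probability. Let $M_{vu}=A_{vu}\one[u\notin U]$. This matrix has row sums at most $j$ and column sums at most $6d$, so $\|M\|\le\sqrt{6jd}$. Since $0\le A'\le M+M^T$ entrywise, $\|A'\|=O(\sqrt d)$.

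Finally, $\Delta_i$ is the difference of independent $\mathrm{Bin}(n/2-1,p)$ and $\mathrm{Bin}(n/2,q)$ variables. With the constant $\theta=\frac12\log(p/q)$,
\[
\avg e^{-\theta\Delta_i}\le\exp\Big(\big(\tfrac n2-1\big)p(e^{-\theta}-1)+\tfrac n2q(e^\theta-1)\Big)\le\exp\Big(1-\tfrac n2(\sqrt p-\sqrt q)^2\Big).
\]
The quantity $\frac n2(\sqrt p-\sqrt q)^2=(1-\sqrt{1-\eps^2})\,d$ is a fixed multiple of $d$. By~\eqref{eq:IT} it is at least $(1+\Omega(1))\log n$. Hence $\prob[\Delta_i<c_0d]\le e^{\theta c_0d}\avg e^{-\theta\Delta_i}=o(1/n)$ for a small enough $c_0>0$. A union bound over $i$ completes the proof.\qed

\subsection{Proof of Proposition~\ref{pr:sparse}}\label{sec:pathproof}

Condition on the planted bisection. Different pairs of nodes of the fold are then adjacent independently, each with probability at most $4\max\{p,q\}\le4d/m$. Count paths by their node sequences. The expected number of paths of length at most $\ell$ between two given distinct nodes is at most
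\begin{equation}\label{eq:paths}
\sum_{r=1}^\ell m^{r-1}\Big(\frac{4d}m\Big)^r\le\frac43\cdot\frac{(4d)^\ell}m\le3m^{-2\eta}.
\end{equation}

Obtain $F$ from the fold by deleting all loops, all parallel edges, all edges on cycles of length at most $\ell+1$, and all edges at a node whose ball of radius $\ell$ in the fold has more than $m^{1-\eta}$ nodes. Then $F$ is simple, satisfies (i), and has balls of the required size.

We first count the deleted edges. The expected number of loops is at most $d$. Consider a possible edge $e$ of $G$ that joins distinct nodes $i,j$ of the fold. If $e$ is present and is deleted, then one of two events occurs in the fold of $G-e$. Either $i$ and $j$ are at distance at most $\ell$, or the balls of radius $\ell$ around them together contain more than $m^{1-\eta}$ nodes. These events are independent of the presence of $e$. By~\eqref{eq:paths} and Markov's inequality, they have probability $O(m^{-\eta})$. So the expected number of deleted edges is $O(dn\,m^{-\eta})$, and with high probability the number is $o(dn)$.

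It remains to prove (ii) and (iii). Given a set $S$ with $1\le s=|S|\le k$, start with the edgeless graph $H$ on $S$. Suppose that some path of $F$, of length at most $\ell$ and with both ends in $S$, is not contained in $H$. This path has a subpath whose two ends lie in $H$ and whose edges and interior nodes do not. Add this subpath to $H$, and repeat.

Let $j=\lceil2/\eta\rceil$. During the first $js$ steps, $H$ has at most $s+js\ell$ nodes. The added subpaths use distinct pairs of nodes. We choose $S$ and the ends of each subpath, and sum over interior nodes as in~\eqref{eq:paths}. This shows that the probability that some set of size $s$ allows $js$ steps is at most
\[
m^s\big((s+js\ell)^2\cdot3m^{-2\eta}\big)^{js}\le m^{s-\eta js}\le m^{-s}
\]
for large $m$, where we used $s\le m^{\eta/20}$ and $\ell\le\log n$. Summing over $s$, with high probability the process stops after fewer than $js$ steps for every $S$. The final graph $H$ then has at most $js\ell\le\mu\ell k$ edges, which proves (iii).

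For $s=2$, each step raises the dimension of the cycle space of $H$ by at most one, so this dimension is less than $2j$. The edge sets of the paths in $H$ between the two nodes of $S$ are distinct elements of one coset of the cycle space. Hence there are at most $2^{2j}=\mu$ of them, which proves (ii).\qed

\end{document}
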